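\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cross}{\textsc{Cross}}
\newcommand{\spread}{\textsc{Spread}}
\newcommand{\decomp}{\textsc{Decompose}}
\newcommand{\cent}{\textsc{Center}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Cache-Oblivious Maximum Flow at Almost Scanning Cost\\ and Applications to Directed Depth-First Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give cache-oblivious algorithms that compute a depth-first search tree of any directed graph with $m$ edges, an exact maximum flow for polynomially bounded integer capacities, and a maximum bipartite matching, each in $O(1+m^{1+\eps}/B)$ expected I/Os. Here $B$ is the block size and $\eps>0$ is any constant. This is within a factor $m^{\eps}$ of the cost of reading the input. Earlier external memory algorithms for directed depth-first search spend at least one I/O per node [Buchsbaum et al., SODA 2000], [Iacono, Jakob and Tsakalidis, 2019], and the almost-linear time algorithms for maximum flow [Chen et al., FOCS 2022] are not known to benefit from blocks.

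The algorithms need no random access: they run in $O(m^{1+\eps})$ expected time on a multitape Turing machine. The main step is a deterministic reduction from approximate maximum flow in an acyclic graph to sorting and to polynomially smaller flow problems of almost linear total size. It uses no dynamic data structures.
\end{abstract}

\section{Introduction}

Searching a graph and routing flow through it take linear or almost linear time when every memory access has unit cost. We study these tasks on directed graphs that do not fit in main memory. Throughout, a graph has $n$ nodes, none of them isolated, and $m$ edges. The problems are:

\begin{itemize}
\item \emph{Depth-first search (DFS)}: Given a root $r$, output the tree and the node numbering produced by a depth-first traversal from $r$. The algorithm may choose the order in which the edges of each node are explored.
\item \emph{Maximum flow}: Given integer edge capacities and nodes $s,t$, output a maximum $s$-$t$ flow and a minimum $s$-$t$ cut. \emph{Maximum bipartite matching} is a special case.
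\end{itemize}

In the \emph{external memory model} \cite{AV88}, one \emph{I/O} moves a block of $B$ consecutive words between the disk and a main memory of $M$ words. A \emph{cache-oblivious} algorithm \cite{FLPR99} knows neither parameter. Reading a graph costs $\Theta(m/B)$ I/Os and sorting its edges costs $\mathrm{Sort}(m)=O(\frac mB\log_{M/B}\frac mB)$ I/Os. An algorithm that follows edges one at a time can lose the whole factor $B$. The central question for external memory graph algorithms is when this loss can be avoided.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
Directed DFS & \cite{BGVW00,ABDHM07} & $(n+\frac mB)\log_2 n+\mathrm{Sort}(m)$\\
 & \cite{IJT19} & $\frac nB(\frac mn)^{\eps}L^2+(n+\frac mB)L$\\
 & New & $m^{1+\eps}/B$\\\hline
Maximum flow, bipartite matching & \cite{CKL22} & $m^{1+o(1)}$\\
 & New & $m^{1+\eps}/B$
\end{tabular}
\caption{Asymptotic I/O-bounds for general directed graphs with $m\ge B$, where $L=\log_{m/(nB)}\frac mB$. The new bounds hold in expectation.}\label{tab}
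\end{table}

\subsection{Previous work}

External memory algorithms for directed DFS \cite{CGG95,BGVW00,ABDHM07} simulate the sequential traversal and use buffering to discard edges to visited nodes. Iacono, Jakob and Tsakalidis \cite{IJT19} improved the priority queues and buffered repository trees behind this approach, and reached sorting cost on sufficiently dense graphs. All these bounds contain a term $\Omega(n)$, so they gain nothing from blocks on sparse graphs. That term has been removed for undirected breadth-first search \cite{MM02}, for DFS in planar directed graphs \cite{AZ03}, and for topological sorting and strong components \cite{CFRY19}. For general directed DFS, Aggarwal, Anderson and Kao \cite{AAK90} gave a parallel algorithm based on matching, whose work is a large polynomial.

Maximum flow takes $m^{1+o(1)}$ time on a RAM \cite{CKL22}. This algorithm and its successors, including the recent one of Li and Wice \cite{LW26}, perform a long adaptive sequence of small updates to dynamic graph data structures. Augmenting path methods reach $n^{2+o(1)}$ time \cite{BBST24}. Simulating the known parallel algorithms takes polynomially many sorting passes. Haeupler, Jiang and Saranurak \cite{HJS26} reduced exact maximum flow to approximate maximum flow in directed acyclic graphs (DAGs). We use their reduction and supply the algorithm for DAGs.

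\subsection{Our contributions}

For every constant $\eps>0$, we solve maximum flow (Theorem~\ref{thm:flow}), bipartite matching (Theorem~\ref{thm:match}) and directed DFS (Theorem~\ref{thm:dfs}) cache-obliviously in $O(1+m^{1+\eps}/B)$ expected I/Os; see Table~\ref{tab}. The bounds hold at every density, and main memory only has to hold a constant number of blocks. They follow from running times of $O(m^{1+\eps})$ on a multitape Turing machine, which to our knowledge are new as well.

We do not reach $O(\mathrm{Sort}(m))$. On sparse graphs our bounds are an improvement whenever $B\ge m^{\Omega(1)}$, while on very dense graphs the DFS bound of \cite{IJT19} remains better.

\subsection{Our approach}

Consider a DAG whose capacities are scaled so that the maximum flow is about $N=m/Q$, where $Q$ is a small power of $m$. We play a game of about $Q$ rounds. In each round we name a cut and find $N$ paths across it. The paths may start and end anywhere, but a node $v$ is an endpoint of at most $w(v)\ge\deg(v)$ of them. Since every node can emit or absorb flow, such paths need only about $N$ edges in total. Section~\ref{sec:local} locates these edges by a sweep along the topological order that solves exact flow problems of size about $N$. The cut objective there is that of local flow methods \cite{OZ14}.

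Section~\ref{sec:dag} records each path as a single \emph{arc}. It chooses the cuts so that after about $m$ arcs, they combine into a large $s$-$t$ flow. The set-up resembles the cut-matching game \cite{KRV09} and the use of cutting planes for matching \cite{BBEMN22}. The cuts come from a cutting plane method that drops constraints in the manner of Atkinson and Vaidya \cite{AV95}. The usual analysis of such methods credits one constraint per round, and we need credit for $N$. We obtain it from an entropy argument related to \cite{KKOV07,HHT23}. To keep paths of different rounds from piling up on an edge, the weights $w$ grow where flow passes, as capacities do in congestion balancing \cite{BPS20}.

Altogether, a problem of size $m$ becomes about $Q$ problems of size $m/Q$. Section~\ref{sec:flow} iterates this reduction. Section~\ref{sec:app} reduces DFS to maximum flow through the path separators of \cite{AA88,Kao88,AAK90}, in a way that needs no edge costs.

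\paragraph{Conventions.}
\emph{Time} means steps of a multitape Turing machine. The notation $\tO$ hides factors polylogarithmic in $m$ and in the largest capacity, with exponents that may depend on the constants we fix. Merge sort handles $x$ records in $\tO(x)$ time. Hence so does a batch of $x$ look-ups in a table of size $x$, and a PRAM algorithm with depth $D$, and with work and input size at most $W$, runs in $\tO(WD)$ time, as in \cite{CGG95}. A subroutine works on a copy of its input, so its time does not depend on the rest of the data.

A \emph{flow call} computes an integral maximum flow and a minimum cut in an arbitrary network with integer capacities. Its \emph{size} is the number of edges. To \emph{augment} a flow is to make a flow call on its residual network, without the edges that enter the source or leave the sink. The result is a maximum flow that carries at least as much as before on every source edge and sink edge. We write $|f|$ for the value of a flow, $\partial X$ for the edges leaving a node set $X$, and $\bar X$ for its complement. Functions on nodes or edges extend to sets by summation.

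\section{Local flows in acyclic graphs}\label{sec:local}

Fix a constant $\kappa\in(0,1)$, assume that $m$ exceeds a suitable constant, and let $k=\lceil m^\kappa\rceil$. In this section $G$ is a topologically sorted DAG with at most $m$ edges and $2m$ nodes, possibly isolated. It has positive integer capacities $u$ and integer weights $w(v)\ge\max\{1,\deg v\}$, all polynomially bounded. For a parameter $\alpha$, we support the following \emph{interface operation}.

\begin{itemize}
\item \cross$(S,N)$: Given a node set $S$ and an integer $1\le N\le m$, return one of the following.
\begin{enumerate}
\item[(a)] An integral flow of value $N$ from $S$ to $\bar S$ that respects $u$ and in which each node $v$ emits or absorbs at most $w(v)$. Moreover, for some set $Y$ with $w(Y)\le\alpha N$, the flows on the edges with no endpoint in $Y$ sum to at most $\alpha N$.
\item[(b)] A node set $X$ with $u(\partial X)+w(X\triangle S)\le\alpha N$.
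\end{enumerate}
\end{itemize}

\begin{theorem}\label{thm:cross}
For some integer $\alpha=\tO(1)$, operation \cross\ can be performed deterministically in $\tO(km)$ time, plus flow calls of size $\tO(N)$ each and of total size $\tO(kN)$.
\end{theorem}

\subsection{Auxiliary operation}

Operation \spread$(D,b)$ takes a DAG $D$ with capacities and weights as above, and integer supplies $b(v)\ge0$ of total $\|b\|\le m^2$. Add a source $s^*$ with an edge of capacity $b(v)$ to each node with $b(v)>0$, and a sink $t^*$ with an edge of capacity $w(v)$ from each node $v$. The cut $P\cup\{s^*\}$ then has capacity
\[
\cost(P)=b(\bar P)+u(\partial P)+w(P).
\]

\begin{lemma}\label{lem:spread}
There are integers $\beta_\ell=O(\log m)^\ell$ such that, if $D$ has at most $k^\ell$ nodes, then \spread\ returns an integral $s^*$-$t^*$ flow $f$ and node sets $P\subseteq Y$ with $\cost(P)\le\beta_\ell|f|$ and $w(Y)\le\beta_\ell|f|$. Every edge of $D$ that carries flow has its tail in $Y$.
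\end{lemma}

\paragraph{Base case.}
For a single node $v$, send $\min\{b(v),w(v)\}$. Return $P=Y=\{v\}$ if $b(v)>w(v)$, and $P=Y=\emptyset$ otherwise. Thus $\beta_0=1$.

\paragraph{Invariants.}
For $\ell\ge1$, cut the topological order into at most $k$ intervals of at most $k^{\ell-1}$ nodes, and process them in order. Let $J$ be the union of the processed intervals. We maintain sets $\{s^*\}\subseteq P\subseteq Y\subseteq J\cup\{s^*\}$, with $w(s^*)=0$.

The \emph{kernel} $H$ consists of all edges from $Y$ to $J$, together with the sink edges of their heads and of the nodes in $Y\setminus\{s^*\}$. Let $h(X)$ be the capacity of the edges of $H$ that leave $X$. Between intervals:
\begin{enumerate}
\item $f$ is a maximum flow in $H$.
\item $h(P)\le\beta_\ell|f|$ and $w(Y)\le\beta_\ell|f|$.
\end{enumerate}
After the last interval, $H$ contains every edge leaving $P$. So the invariants give Lemma~\ref{lem:spread} once $s^*$ is removed from $P$ and $Y$.

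\paragraph{Algorithm.}
The next interval $I$ is processed as follows.
\begin{enumerate}
\item Let $Z$ be the set of nodes in $I$ that have an edge from $P$. Set $c=1$ and $P_I=Y_I=\emptyset$.
\item While $Z\neq\emptyset$:
\begin{enumerate}
\item[2.1.] Form $H^+$ by adding to $H$ the edges from $P$ to $Z$, and an edge $(z,t^*)$ of capacity $c$ for each $z\in Z$. Augment a copy of $f$ in $H^+$. Let $|f|+\rho$ be the resulting value and $a(z)$ the flow on $(z,t^*)$. Compute a minimum cut $X\ni s^*$ of $H^+$.
\item[2.2.] Let $(f',P',Y')=\spread(D[I],a)$, where $a=0$ outside $Z$. Add $Y'$ to $Y_I$.
\item[2.3.] If $\rho<c|Z|/2$, replace $P$ by $P\cap X$ and $Z$ by $Z\cap X$.
\item[2.4.] Else, if $|f'|\le c|Z|/(4\beta_{\ell-1})$, add $P'$ to $P_I$ and replace $Z$ by $Z\setminus P'$.
\item[2.5.] Else, double $c$.
\end{enumerate}
\item Add $I$ to $J$, $P_I$ to $P$ and $Y_I$ to $Y$. Rebuild $H$ and recompute $f$.
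\end{enumerate}

\paragraph{Correctness.}
In Step 2.1 the old sink edges still carry exactly $|f|$, since $f$ is maximum in $H$. Hence $\|a\|=\rho\le\|b\|$. Let $\chi$ be the capacity of the edges from $P\cap X$ to $Z\setminus X$. Then
\[
h(X\setminus Z)+\chi+c|Z\cap X|=|f|+\rho .
\]
Every cut of $H$ has capacity at least $|f|$, so submodularity gives $h(P\cap X)\le h(P)+h(X\setminus Z)-|f|$. It follows that
\begin{equation}\label{eq:sub}
c|Z\cap X|\le\rho\qquad\text{and}\qquad h(P\cap X)+\chi\le h(P)+\rho .
\end{equation}
By the first inequality, Step 2.3 halves $|Z|$. In Step 2.4 we have $a(Z\setminus P')\le\cost(P')\le c|Z|/4$, so $a(Z\cap P')\ge c|Z|/4$ and at least a quarter of $Z$ is removed. Step 2.5 requires $c\le2\rho\le2m^2$. Thus the loop has $O(\log m)$ iterations.

Let $\Delta$ be the increase of $|f|$ in Step 3. We claim that every iteration satisfies
\begin{equation}\label{eq:charge}
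|f'|\le\Delta\qquad\text{and}\qquad\rho\le8\beta_{\ell-1}\Delta .
\end{equation}
For the first bound, take the flow of Step 2.1, reduce the flow into each $z$ to the supply that $f'$ uses there, and continue along $f'$. This is a flow of value $|f|+|f'|$ in the new kernel. For the second bound, suppose first that $c=1$. Then each $z$ can absorb $a(z)\le w(z)$ itself, so $\rho\le\Delta$. If $c>1$, the latest execution of Step 2.5 had $|f'|>(c/2)|Z|/(4\beta_{\ell-1})$, and $Z$ has only shrunk since. Hence $\rho\le c|Z|\le8\beta_{\ell-1}\Delta$.

It remains to restore Invariant 2. No edge leads from $I$ back to $J$. An edge from the final $P$ to $I\setminus P_I$ had its head removed from $Z$ in Step 2.3, and is counted in $\chi$ in that iteration. The edges of the new kernel that leave $P_I$ have capacity at most the sum of the values $\cost(P')$. By \eqref{eq:sub} and \eqref{eq:charge}, processing $I$ therefore increases $h(P)$ by at most
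\[
\sum_{\text{iterations}}\bigl(\rho+\beta_{\ell-1}|f'|\bigr)=O(\beta_{\ell-1}\log m)\,\Delta .
\]
The same bound holds for $w(Y_I)\le\sum\beta_{\ell-1}|f'|$. So $\beta_\ell=O(\beta_{\ell-1}\log m)$ suffices, which proves Lemma~\ref{lem:spread}.

\subsection{Interface operation}

Let $\beta=\beta_\ell$ for the least $\ell$ with $k^\ell\ge2m$. This $\ell$ is bounded by a constant, so $\beta=\tO(1)$. Put
\[
r=\lceil16\beta\ln m\rceil,\qquad K=32\beta^2r,\qquad N'=16\beta^2KN,\qquad\alpha=64\beta^3K .
\]
Operation \cross\ maintains a node set $X$ and a set $Z\subseteq\partial X$ of edges that are not yet paid for. Its calls to \spread\ use capacities $Ku$. They use weights $w(v)$ on $X\triangle S$ and $Kw(v)$ elsewhere.

\paragraph{Algorithm.}
If $|\partial S|\ge N$, return one unit of flow on each of $N$ edges of $\partial S$. Otherwise start with $X=S$ and $Z=\partial S$, and repeat the following iteration. Return $X$ when $Z$ is empty.
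\begin{enumerate}
\item Let $c=\lceil N'/|Z|\rceil$ and $Z'=\{e\in Z:Ku(e)\ge c\}$. If $|Z'|\le|Z|/2$, set $Z=Z'$ and end the iteration.
\item For each edge of $Z'$, add supply $c$ at its tail. Call \spread\ on the reverse of $G[X]$, obtaining $(f^-,P^-,Y^-)$. If $|f^-|<N'/(4\beta)$, remove $P^-$ from $X$, remove from $Z$ the edges with tail in $P^-$, and end the iteration.
\item Split the supply that $f^-$ uses at each node among its edges in $Z'$, in integer amounts $a(e)\le c$. Add supply $a(e)$ at the head of each $e\in Z'$ and call \spread\ on $G[\bar X]$, obtaining $(f^+,P^+,Y^+)$. If $|f^+|<N'/(8\beta^2)$, add $P^+$ to $X$, remove from $Z$ the edges with head in $P^+$, and end the iteration.
\item Take the edges of $G$ used by $f^-$ or $f^+$ with capacities $u$, and the edges of $Z'$ with capacity $\lceil c/K\rceil$. By a flow call, find in this network a flow of value $N$ from $S$ to $\bar S$ in which each node $v$ emits or absorbs at most $w(v)$. Return it.
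\end{enumerate}

\paragraph{Correctness.}
If $|\partial S|\ge N$, then (a) holds with $Y=\emptyset$, because $w(v)\ge\deg v$. Otherwise $|Z|<N$, so $N'\le c|Z|\le2N'\le m^2$ in every iteration.

If an iteration ends in Step 2, then $\cost(P^-)<c|Z|/4$. Fewer than $|Z|/4$ edges of $Z'$ then have their tails outside $P^-$, so at least $|Z|/4$ edges are removed. If it ends in Step 3, then $\cost(P^+)<N'/(8\beta)$ while $a(Z')\ge N'/(4\beta)$. So at least $N'/(8\beta c)\ge|Z|/(16\beta)$ edges are removed. Hence there are at most $r$ iterations.

Consider the quantity $K\bigl(u(\partial X\setminus Z)+w(X\triangle S)\bigr)$, which is initially $0$. An iteration that ends in Step 1, 2 or 3 increases it by at most $c|Z|$, $\cost(P^-)$ or $\cost(P^+)$ respectively, hence by at most $2N'$. So at all times
\[
u(\partial X\setminus Z)+w(X\triangle S)\le2N'r/K=KN .
\]
This gives (b) when $Z$ becomes empty.

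Suppose that Step 4 is reached. A part of $f^-$, reversed and continued through $Z'$ and along $f^+$, is a flow from $X$ to $\bar X$ of value $|f^+|\ge2KN$. The paths that start or end in $X\triangle S$ carry at most $w(X\triangle S)\le KN$. Delete them and divide by $K$. The result is a flow of value at least $N$ in the network of Step 4, so an integral flow of value $N$ exists. It respects $u$, since $\lceil c/K\rceil\le u(e)$ on $Z'$. For $Y=Y^-\cup Y^+$ we have $w(Y)\le4\beta N'=\alpha N$. The edges of the network with no endpoint in $Y$ lie in $Z'$, whose total capacity is at most $2N'$. This gives (a).

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Apart from its recursive calls, \spread$(D,b)$ runs $O(k\log m)$ iterations, each with $O(1)$ sorts of $D$ and $O(1)$ flow calls. Since $w(v)\ge\deg v$ and $b$ is integral, these calls have size $O(\|b\|+w(Y))=\tO(\|b\|)$.

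Each interval is passed to $O(\log m)$ recursive calls, each with supply at most $\|b\|$. The values $\Delta$ of all intervals sum to $|f|\le\|b\|$. So by \eqref{eq:charge}, the supplies of \emph{all} recursive calls sum to $\tO(\|b\|)$. Thus both the total graph size and the total supply grow by a factor $\tO(1)$ per level, and there are $O(1)$ levels. Hence \spread\ takes $\tO(km)$ time, plus flow calls of size $\tO(\|b\|)$ each and $\tO(k\|b\|)$ in total.

Operation \cross\ calls \spread\ $\tO(1)$ times with $\|b\|=\tO(N)$. Its flow call in Step 4 has size $O(w(Y)+|Z'|)=\tO(N)$.
\end{proof}

\section{Approximate maximum flow in acyclic graphs}\label{sec:dag}

Let $k$ and $\alpha$ be as in Section~\ref{sec:local}, let $1\le N\le m/(4\alpha)$ be an integer, and put $Q=m/N$.

\begin{theorem}\label{thm:dag}
Given a topologically sorted DAG with $m$ edges and integer capacities, one can deterministically compute an $s$-$t$ flow and an $s$-$t$ cut whose values are within a factor $\log^{O(1)}m$. This takes $\tO(m(Q^6+kQ))$ time, plus flow calls of size $\tO(N)$ each and of total size $\tO(km)$.
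\end{theorem}

It suffices to solve the following \emph{gap problem}: for capacities $u\le m^2$ that are multiples of $1/m$, return a flow of value at least $N/\log^{O(1)}m$ or a cut of capacity at most $N\log^{O(1)}m$.

To see this, multiply the input capacities by $2^j$, round them down to multiples of $1/m$ and truncate them at $m^2$. Rounding changes a cut by at most $1$, and a returned cut contains no truncated edge. Try $\tO(1)$ consecutive integers $j$. At the smallest the answer must be a cut, and at the largest it must be a flow or a cut of capacity $0$. Unless the maximum flow is $0$, two consecutive values of $j$ therefore give a cut and a flow as required.

\subsection{Data structure}

For a sufficiently large absolute constant $C$, put
\[
T=\lceil CQ\log^2m\rceil,\qquad R=\lceil40Q\rceil,\qquad\mu=\lceil2\alpha TN/m\rceil=\tO(1).
\]

\paragraph{Weights.}
Each edge has a counter $q(e)$, initially $0$, and a weight $\lambda(e)=1+\lfloor q(e)/\mu\rfloor$. The weight $w(v)$ of a node is the sum of $\lambda(e)$ over its incident edges, plus $2\alpha N$ if $v\in\{s,t\}$. An edge is \emph{explicit} once $u(e)\le\lambda(e)$.

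\paragraph{Heights and arcs.}
We keep a vector $y$ in the box $\mathcal B=\{y\in[0,R]^n:y_s=0,\ y_t=R\}$. We also keep a multiset of \emph{arcs}. An arc $(v,v')$ stands for a path from $v$ to $v'$ in the graph. The \emph{rise} of an arc or edge $a=(v,v')$ is $x_a(y)=y_{v'}-y_v$.

\paragraph{Objective.}
Define the differentiable convex function
\[
g(z)=\begin{cases}-1/2,& z\le-1,\\ z+z^2/2,&|z|\le1,\\ 2z-1/2,&z\ge1,\end{cases}
\qquad\text{and let}\qquad p(x)=g(x-1)+\tfrac12\ \ge\ \max\{0,2x-2\}.
\]
Each arc $a$ has a \emph{scale} $r_a\in[1,16R]$ and a function $\varphi_a$. While the arc is \emph{open}, $\varphi_a(x)=g(x/r_a)$. Once it is \emph{closed}, $\varphi_a(x)$ is either $0$ or $g(x/r_a+1)-3/2$. The objective is
\[
\Psi(y)=\sum_{\text{arcs }a}\varphi_a(x_a(y))+\sum_{\text{explicit }e}u(e)\,p(x_e(y)).
\]
The functions $\varphi_a$ and $p$ are convex, vanish at $0$, are at least $-2$, and have derivatives in $[0,2]$.

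\paragraph{Invariant.}
Between rounds, $y$ is \emph{centered}:
\begin{equation}\label{eq:cent}
\langle\nabla\Psi(y),y'-y\rangle\ge-N/32\qquad\text{for all }y'\in\mathcal B .
\end{equation}

\subsection{Auxiliary operations}

\subsubsection{Decomposing a flow}

Operation \decomp\ writes a nonnegative function $f$ on the edges as a sum of at most $m$ weighted paths, such that no node is both the start of one path and the end of another. It reports only endpoints and amounts, which are integral if $f$ is. Given new amounts for the paths, it can later compute the resulting edge flows. A parallel procedure of this kind appears in \cite{AKL24}.

\paragraph{Algorithm.}
For an interval $I$ of the topological order, we decompose the flow on the edges with tail in $I$. For a single node, the edges are the paths. Otherwise recurse on the halves $I_1,I_2$. At each $v\in I_2$, repeatedly take a path of $I_1$ that ends at $v$ and a path of $I_2$ that starts at $v$, and concatenate the largest possible amount. Stop when one kind runs out. Each new path stores the names of its two parts.

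\paragraph{Correctness.}
A new path starts where a path of $I_1$ started and ends where a path of $I_2$ ended, so the condition on starts and ends holds for $I$. Each concatenation uses up a path, so each of the $O(\log m)$ levels has at most $m$ paths. A level is built by sorting. New amounts are passed down from paths to their parts in the same way. Both directions take $\tO(m)$ time.

\subsubsection{Centering}

Operation \cent\ establishes \eqref{eq:cent}. It applies to any objective that is a sum of convex functions of rises, with nonnegative coefficients of total at most $2TN$, provided their derivatives lie in $[0,2]$ and are $16$-Lipschitz.

\paragraph{Algorithm.}
We use the Frank--Wolfe method \cite{FW56}. Compute $\nabla\Psi(y)$ by sorting, and read off from its signs the corner $y'\in\mathcal B$ that maximizes $\Gamma=\langle\nabla\Psi(y),y-y'\rangle$. Stop if $\Gamma\le N/48$. Otherwise replace $y$ by $y+\eta(y'-y)$, where $\eta=1/(2^{13}TR^2)$, and repeat.

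\paragraph{Correctness.}
A step changes each rise by at most $2R\eta$. So it decreases $\Psi$ by at least $\eta\Gamma-64TNR^2\eta^2\ge\eta N/100$. Since $\Psi$ varies by $O(TNR)$ on $\mathcal B$, there are $O(T^2R^3)=\tO(Q^5)$ steps of $\tO(m)$ time each. Fixed-point arithmetic with $O(\log m)$ bits suffices, because rounding errors are then negligible against both the decrease per step and the margin $N/32-N/48$.

\subsection{Algorithm}

Let $r(x)=\max\{1,-16x\}$, and define $\hat g$ by $\hat g(0)=0$ and $\hat g'(x)=g'(x/r(x))/r(x)$. Thus $\hat g'(x)=g'(x)$ for $x\ge-1/16$, and $\hat g'(x)=15/(256|x|)$ below that. So $\hat g$ is convex and satisfies the requirements of \cent.

Start with no arcs, call \cent, and repeat the following round.
\begin{enumerate}
\item If $\Psi(y)\ge TN/8$, stop and return the flow of Lemma~\ref{lem:out}.
\item For $\theta\in\{1,\dots,R\}$, let $S_\theta=\{v:y_v<\theta\}$, and call $\{v:|y_v-\theta|<1\}$ the \emph{slab} of $\theta$. Among the values $\theta$ whose slab has weight at most $N/2$, choose one that minimizes the capacity of the explicit edges in $\partial S_\theta$.
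\item Call \cross$(S_\theta,N)$ on the non-explicit edges, with capacities $\lfloor u\rfloor$ and weights $w$. If it returns a set $X$, stop and return $X$.
\item Otherwise \decomp\ the returned flow $f$ into $N$ unit paths. Create an arc for each path with no endpoint in the slab. Add $\min\{\lambda(e),f(e)\}$ to every counter $q(e)$, and add the terms of the newly explicit edges to $\Psi$.
\item Call \cent, using $\hat g$ as the function of each new arc. Then open each new arc $a$ with scale $r_a=r(x_a(y))$.
\item Close every open arc with $|x_a(y)|\ge r_a$. Its function becomes $0$ if $x_a(y)<0$, and $g(x/r_a+1)-3/2$ otherwise.
\end{enumerate}

Opening and closing an arc do not change its derivative at the current point, so \eqref{eq:cent} holds after every round. Closing an arc increases $\Psi(y)$ by exactly $1/2$. Each round creates between $N/2$ and $N$ arcs. Each of them has rise at least $2$ before Step 5, and at most $w(v)$ of them are incident to any node $v$.

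\subsection{Analysis}

\begin{lemma}\label{lem:load}
During the first $T$ rounds, the edge weights sum to at most $2m$ and the node weights to at most $5m$. The flows of these rounds together put $\tO(u(e))$ on each edge $e$.
\end{lemma}

\begin{proof}
By (a), a round increases the counters by at most $w(Y)+\alpha N\le2\alpha N$ in total. So $\sum_e\lambda(e)\le m+2\alpha TN/\mu\le2m$, and $\sum_vw(v)\le4m+4\alpha N\le5m$.

Fix an edge $e$. Any $\mu$ rounds with $f(e)\ge\lambda(e)$ at least double $\lambda(e)$. So there are $O(\mu\log m)$ such rounds, each with $f(e)\le u(e)$. The other rounds contribute at most the final value of $q(e)$. Before the last round that uses $e$ we have $q(e)<\mu\lambda(e)<\mu u(e)$, so that value is at most $(\mu+1)u(e)$.
\end{proof}

In particular, the explicit edges have total capacity at most $2m\le TN$, so \cent\ applies. Each node lies in at most two slabs, so fewer than $20Q$ slabs have weight above $N/2$. At least $R/2$ values of $\theta$ are therefore available in Step 2.

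The next lemma is what allows a round to make progress proportional to $N$.

\begin{lemma}\label{lem:sparse}
Let $n$ nodes have positive weights $w$ of total $W$. Let $A_1,\dots,A_T$ be multisets of arcs, each with at most $w(v)$ arcs incident to any node $v$. Let $d_1,\dots,d_T$ be real functions on the nodes and let $\sigma\ge1$. Suppose that every arc $(v,v')\in A_j$ satisfies
\[
|d_j(v)-d_j(v')|\ge1\qquad\text{and}\qquad\sum_{i>j}\bigl(d_i(v)-d_i(v')\bigr)^2\le\sigma^2 .
\]
Then $\sum_j|A_j|\le18\sigma^2W\ln n$.
\end{lemma}

\begin{proof}
Pick a node $X$ with $\Pr[X=v]=w(v)/W$. Let $Z_i=d_i(X)+\xi_i$, where the $\xi_i$ are independent centered Gaussians of variance $\sigma^2$. The chain rule for mutual information gives
\[
\sum_jI(X;Z_j\mid Z_{>j})\le\ln n .
\]
We show that the $j$-th term is at least $|A_j|/(18\sigma^2W)$.

Let $\pi_v$ be the density of $Z_{>j}$ given $X=v$; for $j=T$ it is $1$ on a one-point space. Define a random variable $\mathbf a$, using fresh randomness, as follows. Given $X=v$ and $Z_{>j}=z$, it equals each arc of $A_j$ joining $v$ to a node $v'$ with probability
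\[
\frac{\min\{\pi_v(z),\pi_{v'}(z)\}}{w(v)\,\pi_v(z)},
\]
and it equals $\bot$ otherwise. These probabilities sum to at most $1$ by the degree bound. The noise $\xi_j$ is independent of $(X,Z_{>j},\mathbf a)$, and conditioning does not increase differential entropy $\mathrm h$. Hence
\[
I(X;Z_j\mid Z_{>j})=\mathrm h(Z_j\mid Z_{>j})-\mathrm h(\xi_j)\ge\mathrm h(Z_j\mid Z_{>j},\mathbf a)-\mathrm h(\xi_j)=I(X;Z_j\mid Z_{>j},\mathbf a).
\]

Fix $a\in A_j$ with endpoints $v,v'$. The joint density of $(X,Z_{>j},\mathbf a)$ equals $\min\{\pi_v(z),\pi_{v'}(z)\}/W$ at both $(v,z,a)$ and $(v',z,a)$. So given $\mathbf a=a$ and $Z_{>j}$, the node $X$ is uniform on $\{v,v'\}$. The means of $\pi_v$ and $\pi_{v'}$ are at distance at most $\sigma$, which implies $\int\min\{\pi_v,\pi_{v'}\}\ge1/2$. Therefore $\Pr[\mathbf a=a]\ge1/W$.

Under the same conditioning, the two possible laws of $Z_j$ are Gaussians whose means differ by at least $1$. Their total variation distance is at least $1/(3\sigma)$, so each is at distance at least $1/(6\sigma)$ from their average. By Pinsker's inequality, the conditional mutual information is at least $2/(6\sigma)^2=1/(18\sigma^2)$. Summing over $a\in A_j$ proves the claim.
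\end{proof}

\subsubsection{Amortization}

\begin{lemma}\label{lem:rounds}
The algorithm completes at most $T$ rounds.
\end{lemma}

\begin{proof}
Suppose it completes $T$ rounds. Let $y^i$ and $\Psi_i$ be the point and the objective after round $i$, and define the potential $\Phi_i=\Psi_i(y^i)$. Then $\Phi_0\ge0$. We show that $\Phi_T\ge TN/8$, so that the next round stops in Step 1.

Write $\delta_i(a)=x_a(y^i)-x_a(y^{i-1})$. Call an arc \emph{durable} if it is still open after round $T$. From the end of its first round on, a durable arc has $|x_a(y^i)|<r_a$, and $\varphi_a$ is quadratic on this range. All other terms are convex. So \eqref{eq:cent} gives
\[
\Psi_{i-1}(y^i)\ge\Phi_{i-1}-\frac N{32}+\frac12\sum_{a}\Bigl(\frac{\delta_i(a)}{r_a}\Bigr)^2,
\]
where the sum is over the durable arcs created before round $i$.

Now pass from $\Psi_{i-1}(y^i)$ to $\Phi_i$. Newly explicit edges contribute nonnegative terms. A new arc has $x_a(y^i)/r_a\ge-1/16$, so it contributes at least $g(-1/16)\ge-1/16$. Each closing contributes $1/2$.

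Call an arc of round $j$ \emph{calm} if it is durable and $\sum_{i>j}(\delta_i(a)/r_a)^2\le1$. Every other arc contributes at least $1/2$ over time, through its closing or through its quadratic terms. Let $A\ge TN/2$ be the number of arcs and $A_0$ the number of calm arcs. Summing over the rounds,
\begin{equation}\label{eq:pot}
\Phi_T\ge-\frac{TN}{32}-\frac A{16}+\frac{A-A_0}2\ge\frac{3A}8-\frac{A_0}2 .
\end{equation}

Let $a$ be a calm arc of round $j$. We have $x_a(y^{j-1})\ge2$. If $r_a=1$, then $x_a(y^j)<1$. Otherwise $x_a(y^j)=-r_a/16$. In both cases $|\delta_j(a)|\ge r_a/16$. So Lemma~\ref{lem:sparse} applies to the calm arcs with $2^\ell\le r_a<2^{\ell+1}$, using the final node weights, $d_i=16\cdot2^{-\ell}(y^i-y^{i-1})$ and $\sigma=32$. There are $O(\log m)$ values of $\ell$, so $A_0=O(m\log^2m)$, with a constant independent of $C$. For $C$ large enough, $A_0\le TN/8\le A/4$. Then \eqref{eq:pot} gives $\Phi_T\ge A/4\ge TN/8$.
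\end{proof}

\subsubsection{The output}

\begin{lemma}\label{lem:out}
A set $X$ returned in Step 3 is an $s$-$t$ cut of capacity $\tO(N)$. If the algorithm stops in Step 1, then a feasible $s$-$t$ flow of value $N/\tO(1)$ can be computed in $\tO(Qm)$ time.
\end{lemma}

\begin{proof}
Consider Step 3. Since $w(s),w(t)>\alpha N$, neither $s$ nor $t$ lies in $X\triangle S_\theta$. So $X$ is an $s$-$t$ cut. A non-explicit edge has $u(e)\le2\lfloor u(e)\rfloor$, so those in $\partial X$ have total capacity at most $2\alpha N$. The explicit edges incident to $X\triangle S_\theta$ have capacity at most $w(X\triangle S_\theta)\le\alpha N$.

The remaining edges of $\partial X$ are explicit and lie in $\partial S_\theta$. An edge $e$ leaves at most $\max\{0,x_e\}+1\le p(x_e)/2+2$ of the sets $S_1,\dots,S_R$. Since Step 1 did not stop and $\varphi_a\ge-2$, we have $\sum u(e)p(x_e)\le3TN$, summing over the explicit edges. Step 2 takes the best of at least $R/2$ values of $\theta$. So the remaining edges have capacity at most $\frac2R(\frac32TN+4m)=\tO(N)$.

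Now consider Step 1. Send $\varphi_a'(x_a(y))\in[0,2]$ along the path of each arc $a$, using the stored decompositions. Send $u(e)p'(x_e(y))$ along each explicit edge $e$. Call the sum $\bar f$. By Lemma~\ref{lem:load}, $\bar f(e)=\tO(u(e))$.

The net inflow of $\bar f$ at a node $v$ is $\iota(v)=\partial\Psi/\partial y_v$. Since $\Psi$ is convex and vanishes at the origin, $\langle\iota,y\rangle\ge\Psi(y)\ge TN/8$. Let $O$ be the set of nodes other than $s,t$ with $\iota(v)<0$. Apply \eqref{eq:cent} to the corner that equals $R$ on $O\cup\{t\}$ and $0$ elsewhere. This gives
\[
\iota(t)-\sum_{v\in O}|\iota(v)|\ge\frac{TN/8-N/32}{R}\ge2N .
\]
Rounding the derivatives down to $O(\log m)$ bits keeps the left side above $N$. So when we \decomp\ $\bar f$, the paths from $s$ to $t$ carry at least $N$. Keep only these, and divide by $\tO(1)$ to respect the capacities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
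Lemmata~\ref{lem:rounds} and~\ref{lem:out} solve the gap problem in $\tO(Q)$ rounds. By Theorem~\ref{thm:cross}, a round takes $\tO(km+Q^5m)$ time, plus flow calls of size $\tO(N)$ each and $\tO(kN)$ in total.
\end{proof}

\section{Cache-oblivious maximum flow}\label{sec:flow}

We use the efficient parallel reduction of Haeupler, Jiang and Saranurak, stated here in terms of its oracle calls.

\begin{theorem}[{\cite[Theorem 1.3 and Section 1.2]{HJS26}}]\label{thm:hjs}
Suppose an oracle returns an $m^{o(1)}$-approximate maximum flow and minimum cut in a DAG whose topological order is given. Then a randomized parallel algorithm computes, with high probability, an exact maximum flow in any directed graph with $m$ edges and polynomially bounded integer capacities. It calls the oracle on DAGs of total size $m^{1+o(1)}$, and otherwise uses $m^{1+o(1)}$ work and $m^{o(1)}$ depth.
\end{theorem}

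Three standard steps turn this algorithm into a flow call. First, flows can be made integral without losing value, in near-linear work and polylogarithmic depth \cite{Coh95}. Second, capacity scaling \cite{Gab85} reduces capacities up to $U$ to $O(\log 2U)$ instances with capacities $O(m)$. Third, one more maximum flow finds the nodes reachable from a given node. For this, make all capacities large, add a unit edge from every node to a new sink, and see which of these edges are saturated. Applied to the residual network, this yields a minimum cut. We check that flow and cut are feasible and have equal value, and repeat on failure, so the answer is always correct.

\begin{theorem}\label{thm:flow}
For every constant $\eps>0$, an integral maximum flow and a minimum cut in a directed graph with $m$ edges and polynomially bounded integer capacities can be computed in $O(m^{1+\eps})$ expected time on a multitape Turing machine. They can be computed cache-obliviously in $O(1+m^{1+\eps}/B)$ expected I/Os, provided $M/B$ exceeds a constant depending on $\eps$.
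\end{theorem}

\begin{proof}
Call $\delta$ \emph{attainable} if flow calls of any size $m$, with any integer capacities, can be answered in $\tO(m^{1+\delta})$ expected time. The value $\delta=2$ is attainable. Indeed, capacity scaling needs $\tO(m)$ augmenting paths, and each is found with $O(m)$ sorts.

Let $\delta\in(0,2]$ be attainable. Apply Theorem~\ref{thm:dag} with $N=\lceil m^{1-\delta/12}\rceil$ and $\kappa=\delta^2/48$, solving instances below a constant size directly. Outside the flow calls it takes $\tO(m^{1+\delta/2})$ time. The flow calls take expected time
\[
\tO\bigl(km\cdot N^{\delta}\bigr)=\tO\bigl(m^{1+\delta-\delta^2/16}\bigr),
\]
which dominates. Use this as the oracle of Theorem~\ref{thm:hjs}, and simulate the rest of that algorithm by sorting in $m^{1+o(1)}$ time. It follows that $\delta-\delta^2/20$ is attainable.

The iterates of $\delta\mapsto\delta-\delta^2/20$ starting from $2$ tend to $0$. After a number of steps that depends only on $\eps$, we reach an attainable $\delta<\eps$.

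For the I/O-bound, store each tape in an array. During any $B$ consecutive steps, each head visits at most two blocks. So $B$ steps cost $O(1)$ I/Os, and the simulation uses neither $B$ nor $M$.
\end{proof}

\section{Applications to graph algorithms}\label{sec:app}

\subsection{Bipartite matching}

\begin{theorem}\label{thm:match}
A maximum matching in a bipartite graph with $m$ edges can be computed within the time and I/O-bounds of Theorem~\ref{thm:flow}.
\end{theorem}

\begin{proof}
Build the usual unit-capacity network by sorting, and take an integral maximum flow.
\end{proof}

\subsection{Directed depth-first search}

Call a task \emph{easy} if it takes $\tO(m)$ expected time, plus flow calls of size $O(m)$ each and of expected total size $\tO(m)$. Reachability from a set of nodes is easy, as in Section~\ref{sec:flow}. So is finding node-disjoint paths: use unit node capacities, and list the paths of the flow by pointer jumping. Computing the strong components in topological order is easy too. This follows from Schudy's Las Vegas algorithm \cite{Sch08}, which reduces the task to $O(\log^2n)$ multi-source reachability queries, with near-linear additional work and polylogarithmic additional depth.

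We may assume that $r$ reaches every node. A node set is \emph{light} if the subgraph it induces has no strong component with more than $n/2$ nodes. A \emph{separator} is a family of node-disjoint directed paths such that the set $F$ of the remaining \emph{free} nodes is light. As in \cite{AA88,AAK90}, we repeatedly reduce the number of paths in a separator, using the following observation.

\begin{lemma}\label{lem:giant}
Let $F,D,U$ be disjoint and let $F$ be light. If neither $F\cup D$ nor $F\cup U$ is light, then some path from $D$ to $U$ has all its inner nodes in $F$.
\end{lemma}

\begin{proof}
The large strong component of $F\cup D$ meets $D$, and that of $F\cup U$ meets $U$. They share a node, which lies in $F$. Walk from $D$ to this node in the first component, and on to $U$ in the second. Keep the part from the last node of $D$ to the first node of $U$.
\end{proof}

\subsubsection{Selecting links}

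Let $\ell=\lceil\log_2(n+1)\rceil$. Suppose that $a$ paths of a separator are \emph{active} and some others are \emph{waiting}. The \emph{front} of a waiting path with $q$ nodes consists of its first $\lceil q/2\rceil$ nodes. A \emph{link} is a path from a node of an active path, through free nodes, to a front.

A set of nodes of active paths is \emph{independent} if they start node-disjoint links that end on distinct waiting paths. These sets form a matroid (a gammoid). An independent set $I$ \emph{spans} $v$ if $v\in I$ or $I\cup\{v\}$ is dependent.

\begin{lemma}\label{lem:select}
It is easy to compute an independent set $I$ with its links, and a family $\mathcal E$ of active paths disjoint from $I$, with the following properties. Each active path has at most one node in $I$, and $I$ spans all later nodes of that path. The set $I$ spans all nodes of the paths in $\mathcal E$. Finally, $|I|+|\mathcal E|\ge a/(\ell+1)$.
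\end{lemma}

\paragraph{Algorithm.}
List each active path from its last node to its first, followed by a dummy entry. Each list has a \emph{window}, initially the whole list. Start with $I=\emptyset$ and perform $\ell$ passes:
\begin{enumerate}
\item Each list that has no node in $I$, and whose window has length $q\ge2$, \emph{offers} the first $\lfloor q/2\rfloor$ entries of its window.
\item Build the network of links, with unit capacity on each node and on each waiting path. Join the source by a unit edge to each node of $I$, and to a new node for each offering list. Join that new node to the list's offers by edges of infinite capacity. Find a flow that uses all of $I$, augment it, and compute a minimum cut $X$. A list that receives flow is \emph{matched} to the offer it uses.
\item If the node of a matched list lies in $X$, add its match to $I$. Every other matched list shrinks its window to its offers, and records its match as its \emph{candidate}, replacing any earlier one. Every unmatched list deletes its offers from its window.
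\end{enumerate}
Now consider the lists with no node in $I$. Let $\mathcal E$ consist of those without a candidate. Group the candidates of the others by the pass that recorded them, and let $\mathcal C$ be a largest group. By one more augmentation, extend $I$ to a maximal independent subset of $I\cup\mathcal C$.

\paragraph{Correctness.}
In each pass, $I$ together with all matches is independent. We claim that after Step 3, $I$ spans the offers of every list whose node lies in $X$.

Unit node capacities are modeled by splitting a node into an entrance and an exit. Let $A$ be the set of nodes of active paths whose entrance lies in $X$. It contains these offers, as no infinite edge is cut. The rank of $A$ is at most the capacity of the edges of $\partial X$ that do not start at the source. These edges are saturated, and each flow path crosses the cut exactly once. So their capacity equals the number of flow paths whose first edge stays in $X$. The links of these paths start at distinct nodes of the updated $I\cap A$. Hence $I\cap A$ is a basis of $A$, which proves the claim.

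The node of an unmatched list lies in $X$, because its source edge is unsaturated. So $I$ always spans all entries before a window. It also spans all entries before a node added in Step 3. After $\ell$ passes, each list with no node in $I$ has a window of length one. If the list has no candidate, this window is the dummy, so $I$ spans the whole path. Otherwise the right end of the window has not moved since the candidate was recorded. The candidate then lies in or before the window, so $I$ spans all entries before it.

Before the final extension we have $a\le|I|+|\mathcal E|+\ell|\mathcal C|$. Since $\mathcal C$ is independent, the extended set has size at least $\max\{|I|,|\mathcal C|\}$. This proves Lemma~\ref{lem:select}.

\subsubsection{Shrinking a separator}

\begin{lemma}\label{lem:halve}
Given a separator with $p\ge2\ell+2$ paths, it is easy to compute one with at most $p/2$ paths.
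\end{lemma}

\paragraph{Algorithm.}
Let $a=\lfloor p/(2\ell+2)\rfloor$. Paths are active, waiting or \emph{finished}, and empty paths are dropped. Initially all paths are waiting. Repeat:
\begin{enumerate}
\item Activate waiting paths until $a$ paths are active. Stop if no waiting path is left.
\item Apply Lemma~\ref{lem:select}. For each link from a node $v$ to a node $z$, cut off the \emph{tail} of the active path after $v$. Replace it by the link, followed by the part of the waiting path from $z$ on. The part before $z$ keeps waiting.
\item Let $F$ be the set of nodes that are still free. Let $U$ be the union of the fronts of the waiting paths that received no link. If $F\cup U$ is light, free $U$ and declare the tails finished.
\item Otherwise free the set $D$ of all nodes on the tails and on the paths of $\mathcal E$.
\end{enumerate}

\paragraph{Correctness.}
A path from $D$ to $U$ through $F$ would be one more disjoint link to an unused waiting path. This is impossible, since $I$ spans $D$ and is disjoint from it. By Lemma~\ref{lem:giant}, $F\cup D$ is light in Step 4. So we always have a separator.

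A round that frees $U$ at least halves every waiting path. There are at most $\ell$ such rounds, and each creates at most $a$ finished paths. Hence at most $a(\ell+1)\le p/2$ paths remain at the end.

To count the other rounds, give a waiting path with $q$ nodes the potential $1+\lfloor\log_2q\rfloor$. The total is initially at most $p\ell$ and never increases. Each link lowers it by at least $1$. So does each freed path of $\mathcal E$, when the next Step 1 replaces it. Every round that reaches Step 4, except possibly the last, thus releases at least $a/(\ell+1)$. So there are $O(\ell^3)$ rounds, which proves Lemma~\ref{lem:halve}.

\begin{lemma}\label{lem:path}
It is easy to compute a path that starts at $r$ and whose complement is light.
\end{lemma}

\begin{proof}
Start with $n$ one-node paths, and apply Lemma~\ref{lem:halve} until $O(\log n)$ paths remain. Then merge them one at a time, following Kao \cite{Kao88}. Given two paths, free the longest suffix of the first that keeps the free set light, and then the longest such prefix of the second. Both are found by binary search. If neither path vanishes, apply Lemma~\ref{lem:giant} to the last node of the first path and the first node of the second, and join the paths through free nodes.

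When one path is left, do the same with its two ends. This leaves nothing, a single node, or a cycle, whose complement is light. In the first case return the path $(r)$. Otherwise follow a path from $r$ until it first meets the node or cycle, and continue along the cycle through all its other nodes.
\end{proof}

\subsubsection{Building the tree}

\begin{theorem}\label{thm:dfs}
For every constant $\eps>0$, a DFS tree and a DFS numbering of any directed graph with $m$ edges can be computed in $O(m^{1+\eps})$ expected time on a multitape Turing machine. They can be computed cache-obliviously in $O(1+m^{1+\eps}/B)$ expected I/Os, under the memory assumption of Theorem~\ref{thm:flow}.
\end{theorem}

\begin{proof}
An ordered spanning out-tree is a DFS tree if and only if, in its traversal, the head of every edge of the graph is discovered before the tail is finished.

Start with the path $P$ of Lemma~\ref{lem:path} as the tree. Sort the strong components of $G-P$ topologically. Let $V_1$ be the longest prefix with at most $n/2$ nodes, $V_2$ the next component, and $V_3$ the rest. Each has at most $n/2$ nodes. For $i=1,2,3$:
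\begin{enumerate}
\item List the edges $(x_1,r_1),(x_2,r_2),\dots$ from the current tree to $V_i$, in postorder of their tails.
\item Label each node of $V_i$ by the least $j$ such that $r_j$ reaches it in $G[V_i]$. Let $C_j$ be the set of nodes with label $j$.
\item For each nonempty $C_j$, recursively compute a DFS tree of $G[C_j]$ from $r_j$. Attach these trees in order of $j$, each as a new last child of $x_j$.
\end{enumerate}

Every node of $V_i$ gets a label, because a path to it from $r$ follows the topological order after its last visit to $P$. Labels do not increase along the edges of $G[V_i]$. So if $C_j$ is nonempty, then $r_j$ reaches all of it within $G[C_j]$.

The attachments preserve the order of events among the old nodes. The new subtrees are traversed in order of $j$, and subtree $j$ is traversed before $x_j$ is finished. We check the condition on the new edges.
\begin{itemize}
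\item An edge within a set $C_j$ satisfies it by recursion.
\item An edge between two such sets leads to a smaller label, hence to an earlier subtree.
\item The head of $(x_j,r_j)$ has label at most $j$, so it is discovered before $x_j$ is finished.
\item An edge from $V_i$ to the old tree leads to $P$, whose nodes are all discovered before any node is finished.
\end{itemize}
Hence the final tree is a DFS tree.

To compute the labels, find the nodes reached from the first half of the $r_j$. Recurse on these nodes with the first half, and on the other nodes with the remaining $r_j$ that lie among them. This gives $O(\log m)$ levels of reachability problems on disjoint subgraphs. Tree orders are computed by Euler tours and pointer jumping.

The main recursion has depth $O(\log n)$, and the graphs at each depth are disjoint. So the whole task is easy. Theorem~\ref{thm:flow}, applied with $\eps/2$, gives the time bound, and the I/O-bound follows as in its proof.
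\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKL24} A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White and P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. SODA 2024.
\bibitem{AA88} A. Aggarwal and R. J. Anderson. A random NC algorithm for depth first search. \emph{Combinatorica} 8, 1988.
\bibitem{AAK90} A. Aggarwal, R. J. Anderson and M.-Y. Kao. Parallel depth-first search in general directed graphs. \emph{SIAM J. Comput.} 19, 1990.
\bibitem{AV88} A. Aggarwal and J. S. Vitter. The input/output complexity of sorting and related problems. \emph{Commun. ACM} 31, 1988.
\bibitem{ABDHM07} L. Arge, M. A. Bender, E. D. Demaine, B. Holland-Minkley and J. I. Munro. An optimal cache-oblivious priority queue and its application to graph algorithms. \emph{SIAM J. Comput.} 36, 2007.
\bibitem{AZ03} L. Arge and N. Zeh. I/O-efficient strong connectivity and depth-first search for directed planar graphs. FOCS 2003.
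\bibitem{AV95} D. S. Atkinson and P. M. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. \emph{Math. Program.} 69, 1995.
\bibitem{BBST24} A. Bernstein, J. Blikstad, T. Saranurak and T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. FOCS 2024.
\bibitem{BPS20} A. Bernstein, M. Probst Gutenberg and T. Saranurak. Deterministic decremental reachability, SCC, and shortest paths via directed expanders and congestion balancing. FOCS 2020.
\bibitem{BBEMN22} J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay and D. Nanongkai. Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.
\bibitem{BGVW00} A. L. Buchsbaum, M. Goldwasser, S. Venkatasubramanian and J. R. Westbrook. On external memory graph traversal. SODA 2000.
\bibitem{CFRY19} N. Cao, J. T. Fineman, K. Russell and E. Yang. I/O-efficient algorithms for topological sort and related problems. SODA 2019.
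\bibitem{CKL22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
\bibitem{CGG95} Y.-J. Chiang, M. T. Goodrich, E. F. Grove, R. Tamassia, D. E. Vengroff and J. S. Vitter. External-memory graph algorithms. SODA 1995.
\bibitem{Coh95} E. Cohen. Approximate max-flow on small depth networks. \emph{SIAM J. Comput.} 24, 1995.
\bibitem{FW56} M. Frank and P. Wolfe. An algorithm for quadratic programming. \emph{Naval Res. Logist. Quart.} 3, 1956.
\bibitem{FLPR99} M. Frigo, C. E. Leiserson, H. Prokop and S. Ramachandran. Cache-oblivious algorithms. FOCS 1999.
\bibitem{Gab85} H. N. Gabow. Scaling algorithms for network problems. \emph{J. Comput. Syst. Sci.} 31, 1985.
\bibitem{HHT23} B. Haeupler, D. E. Hershkowitz and Z. Tan. Parallel greedy spanners. arXiv preprint, 2023.
\bibitem{HJS26} B. Haeupler, Y. Jiang and T. Saranurak. DAG projections: Reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.
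\bibitem{IJT19} J. Iacono, R. Jakob and K. Tsakalidis. Cache-oblivious priority queues with decrease-key and applications to graph algorithms. arXiv:1903.03147, 2019.
\bibitem{Kao88} M.-Y. Kao. All graphs have cycle separators and planar directed depth-first search is in DNC. AWOC 1988.
\bibitem{KKOV07} R. Khandekar, S. Khot, L. Orecchia and N. K. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
\bibitem{KRV09} R. Khandekar, S. Rao and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM} 56, 2009.
\bibitem{LW26} J. Li and A. Wice. Maximum flow without the outer IPM. arXiv:2608.17384, 2026.
\bibitem{MM02} K. Mehlhorn and U. Meyer. External-memory breadth-first search with sublinear I/O. ESA 2002.
\bibitem{OZ14} L. Orecchia and Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
\bibitem{Sch08} W. Schudy. Finding strongly connected components in parallel using $O(\log^2 n)$ reachability queries. SPAA 2008.
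\end{thebibliography}

\end{document}
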